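\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\def\pr{\mathsf{P}}
\def\ep{\mathsf{E}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cR{\mathcal{R}}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Exponential Localization of Randomly Reinforced Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the edge-reinforced random walk in which each crossing adds a random amount to the weight of the edge. On a star it is a randomly reinforced urn, and on a lattice it is an infinite system of interacting urns of this kind. For every positive reinforcement distribution with a finite moment of some order greater than one, we prove that the walk with small initial weights is recurrent on $\mathbb Z^d$, and on every graph of polynomial growth. Its occupation frequencies converge almost surely to a positive, exponentially decaying limit, and its range at time $n$ has radius of order $\log n$. The reinforcements may also depend on the past. For constant reinforcement, localization is a theorem of Sabot and Tarr\`es and of Angel, Crawford and Kozma, whose proofs represent the walk as a mixture of Markov chains. Our proof uses neither such a representation nor exchangeability. For unequal reinforcement means we find the exact growth rates on finite graphs.
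\end{abstract}

\section{Introduction}

The asymptotic theory of the randomly reinforced urn (RRU) has been developed by Muliere, Paganoni and Secchi (2006), Aletti, May and Secchi (2009), May and Flournoy (2009), and Zhang, Hu, Cheung and Chan (2014), among others. In this model a drawn ball is returned with a random number of balls of its color. The draws are in general not exchangeable, yet much of the behavior of the P\'olya urn survives. Zhang (2014), on the way to a Gaussian approximation of the two-color urn, showed by a martingale argument that a moment of order $q>1$ is enough for $Y_{n,1}/Y_{n,2}^{m_1/m_2}$ to have a limit in $(0,\infty)$. Here $Y_{n,k}$ is the number of balls of color $k$ and $m_k$ is its mean reinforcement. In particular, no color takes over when the means are equal. We ask whether the localization of reinforced random walk, which concerns infinitely many interacting P\'olya urns, also survives random reinforcement.

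The model is the following. Let $G=(V,E)$ be a connected, locally finite simple graph. Every edge has initial weight $Y_0(e)=a>0$, and a walker starts at $X_0=o$. Given the history $\mathcal F_n$, it crosses an edge $e\ni X_n$ with probability
$$ \frac{Y_n(e)}{Y_n(X_n)},\qquad\text{where } Y_n(x)=\sum_{e\ni x}Y_n(e). $$
A random amount $U_{n+1}\ge0$ is then added to the weight of the crossed edge $e_{n+1}=\{X_n,X_{n+1}\}$. We call $\{X_n\}$ a \emph{randomly reinforced random walk}. On a star with center $o$ and with independent reinforcements, the weights at even times form a multi-color RRU.

The case $U_n\equiv1$ is the linearly edge-reinforced walk of Coppersmith and Diaconis (1986). Pemantle (1988) found its phase transition on trees. Sabot and Tarr\`es (2015), building on Disertori and Spencer (2010), and Angel, Crawford and Kozma (2014) proved that it is recurrent for small $a$ on graphs of bounded degree, with exponentially decaying limit weights. It is recurrent on $\mathbb Z^2$ for all $a$ (Sabot and Zeng (2019)), and transient on $\mathbb Z^d$, $d\ge3$, for large $a$ (Disertori, Sabot and Tarr\`es (2015)). These results rest on partial exchangeability, which makes the walk a mixture of Markov chains (cf.\ Diaconis and Freedman (1980)). That property is lost when the reinforcement is perturbed.

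The results available without exchangeability concern other regimes. Under strong superlinear reinforcement the walk ends up on a single edge (Limic and Tarr\`es (2007), Cotar and Thacker (2017)). The once-reinforced walk is recurrent on cylinders when the reinforcement is strong (Kious, Schapira and Singh (2021)). It is transient on non-amenable graphs and in high dimensions when the reinforcement is weak (Collevecchio and Tarr\`es (2025), Elboim and Kozma (2026)). To our knowledge, recurrence on $\mathbb Z^d$, $d\ge2$, was not known for any non-degenerate distribution of i.i.d.\ reinforcements.

Our aim is to prove localization for random reinforcement in every dimension. For small $a$ we show that (i) the walk is recurrent; (ii) its range at time $n$ lies between two balls with radii of order $a\log n$; and (iii) its occupation frequencies converge to a positive limit that decays at an exponential rate of order $1/a$. The main new tool is a supermartingale built from an effective conductance (Lemma \ref{lem:trap}). It shows that a trap can hardly deepen once its conductance to the outside is large, however the walker re-enters it.

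Several ingredients come from earlier work. The vertex clocks are those of Sabot and Tarr\`es (2015), and go back to Rubin's construction in Davis (1990). Our normalized vertex weights are analogous to the random potential of Sabot, Tarr\`es and Zeng (2017). The induction on scales follows the pattern of Fr\"ohlich and Spencer (1983) and von Dreifus and Klein (1989). The use of supermartingales in place of spatial independence is close to the ``demon'' of Elboim and Kozma (2026).

Sections 2 and 3 state the results for equal and unequal reinforcement means. Section 4 lists open problems, and the main proofs are in the Appendix.

Throughout, $|x|$ is the graph distance from $o$ to $x$, $|e|=\min_{x\in e}|x|$, and $B(x,r)$ is the closed ball. We write $N_n(e)$ for the number of crossings of $e$ in the first $n$ steps, and $\cR_n=\{X_0,\dots,X_n\}$. Let $\mathcal A_n=\sigma(\mathcal F_n,X_{n+1})$. The reinforcements are adapted, and we assume that there are constants $1<q\le2$, $b\ge1$, $0<u\le1$, $0\le\epsilon<1$ and $m_e>0$ such that, almost surely for all $n$,
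\begin{align}
&\ep[U_{n+1}^q|\mathcal A_n]\le b,\qquad
\big|\ep[U_{n+1}|\mathcal A_n]-m_{e_{n+1}}\big|\le b\,(1+Y_n(e_{n+1}))^{1-q},\label{A1}\\
&\pr(U_{n+1}<u|\mathcal A_n)\le\epsilon.\label{A2}
\end{align}

\section{Equal reinforcement mean case}

In this section $m_e=1$ for all $e$. Any common mean reduces to this case on rescaling the weights. The graph is infinite and has polynomial growth: for some $D\ge2$ and $d\ge1$,
\begin{equation}\label{growth}
|B(x,r)|\le Dr^d,\qquad x\in V,\ r\ge1.
\end{equation}
The main result is the following.

\begin{thm}\label{th1}
There are $\epsilon_0,\kappa>0$, depending only on $D$ and $d$, and $a_0=a_0(D,d,q,b,u)>0$ with the following property. If $\epsilon\le\epsilon_0$ and $a\le a_0$, then almost surely every edge is crossed infinitely often,
\begin{equation}\label{loc}
N_n(e)\le\Gamma\,n\exp\{-\kappa|e|/a\}\qquad\text{for all $n$ and $e$,}
\end{equation}
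where $\Gamma$ is a finite random variable, and
\begin{equation}\label{range}
B(o,\kappa a\log n)\subset\cR_n\subset B(o,\kappa^{-1}a\log n)\qquad\text{for all large }n.
\end{equation}
\end{thm}

The next theorem is the counterpart, for the infinite system, of the convergence of the urn proportion to a point of $(0,1)$.

\begin{thm}\label{th2}
Under the conditions of Theorem \ref{th1} there is a random probability vector $\pi$ on $E$ such that, almost surely,
$$ \sum_{e\in E}\Big|\frac{N_n(e)}n-\pi(e)\Big|\to0\quad\text{and}\quad\frac{Y_n(e)}n\to\pi(e)\ \text{ for all }e. $$
Moreover, for a finite random variable $\Gamma$ and all $e$,
$$ \Gamma^{-1}\exp\{-|e|/(\kappa a)\}\le\pi(e)\le\Gamma\exp\{-\kappa|e|/a\}. $$
\end{thm}

\begin{rem}
The transition probabilities therefore converge to those of the positive recurrent reversible chain with conductances $\pi$. The walker spends a positive fraction of its time at every vertex.
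\end{rem}

\begin{rem}
The smallness of $a$ cannot be dropped on $\mathbb Z^d$, $d\ge3$, by the transience theorem of Disertori, Sabot and Tarr\`es (2015).
\end{rem}

We give three corollaries. The first one uses the fact that $\epsilon_0$ does not depend on $q$, $b$ or $u$.

\begin{cor}
Let the reinforcements be i.i.d.\ copies of $U$, with $U_{n+1}$ independent of $\mathcal A_n$. Suppose that $U>0$ a.s.\ and $\ep U^q<\infty$ for some $q>1$. Then, for every $d$ and all sufficiently small $a$, the walk on $\mathbb Z^d$ is recurrent, its occupation frequencies converge to a positive, exponentially decaying limit, and
$$ 0<\liminf_{n\to\infty}\frac{|\cR_n|}{(\log n)^d}\le\limsup_{n\to\infty}\frac{|\cR_n|}{(\log n)^d}<\infty\quad a.s. $$
\end{cor}

{\it Proof.} We may take $q\le2$. Rescale so that $\ep U=1$, and choose $u$ with $\pr(U<u)\le\epsilon_0$. $\Box$

The second corollary covers the success-driven rule of response-adaptive designs.

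\begin{cor}
The same conclusions hold for Bernoulli reinforcements with success probability $p\ge1-\epsilon_0$.
\end{cor}

{\it Proof.} Divide the weights by $p$ and take $u=1$. $\Box$

The third shows that exact linearity is not needed for deterministic rules either.

\begin{cor}
The same conclusions hold if the $k$-th crossing of each edge adds a fixed amount $\Delta_k>0$, where $\Delta_k=1+O(k^{-\gamma})$ for some $0<\gamma\le1$.
\end{cor}

{\it Proof.} Before the $k$-th crossing of $e$ we have $1+Y_n(e)=O(k)$, uniformly in $a\le1$. So \eqref{A1} holds with $q=1+\gamma$, and \eqref{A2} holds with $u=\inf_k\Delta_k$ and $\epsilon=0$. $\Box$

\section{Unequal reinforcement mean case}

When the means differ, the colors of an RRU grow at different polynomial rates. The same rates appear on every finite graph, whatever its geometry.

\begin{thm}\label{th3}
Let $G$ be finite, let $a>0$ be arbitrary, and put $m^*=\max_em_e$. Then for every edge $e$ the ratio $N_n(e)/n^{m_e/m^*}$ converges almost surely to a limit in $(0,\infty)$, and $Y_n(e)/N_n(e)\to m_e$ a.s.
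\end{thm}

In particular, $Y_n(e)/Y_n(f)^{m_e/m_f}$ has a limit in $(0,\infty)$ for any two edges, as in the two-color result of May and Flournoy (2009) and Zhang (2014). Every edge of maximal mean keeps a positive share of the time, even if these edges are separated by edges whose share tends to zero.

\section{Concluding Remark}

For constant reinforcement, localization is known on all graphs of bounded degree. Our induction uses polynomial growth, and we have not removed this assumption. We also do not know what happens on $\mathbb Z^d$ when the means are unequal, or when $\pr(U=0)$ is close to one.

For large $a$ it is natural to expect recurrence on $\mathbb Z^2$ and transience on $\mathbb Z^d$, $d\ge3$, for i.i.d.\ reinforcements. The present method does not reach this regime.

Finally, the questions that Zhang (2014) treats or raises for one urn now make sense for the infinite system. Is there a Gaussian approximation of $N_n/n-\pi$? Is the law of $\pi(e)$ absolutely continuous?

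\appendix
\section{Proof of the main results}

Put $\theta=(q-1)/2\in(0,1/2]$. We shall use the elementary inequality
\begin{equation}\label{elem}
(1+t)^{\pm s}\le1\pm st+st^q,\qquad t\ge0,\ 0<s\le1.
\end{equation}
Let $\xi_1,\xi_2,\dots$ be standard exponential variables, independent of each other and of $\mathcal F_\infty$, and let $\mathcal G_n=\sigma(\mathcal F_n,\xi_1,\dots,\xi_n)$. Supermartingales refer to $\{\mathcal G_n\}$. Define the \emph{clocks} and the error sums by
$$ T_n(x)=\sum_{k<n}I\{X_k=x\}\frac{\xi_{k+1}}{Y_k(x)},\qquad
\Sigma_n(e)=\sum_{k<n}\frac{I\{e_{k+1}=e\}}{(1+Y_k(e))^{1+\theta}}. $$
For $e=\{i,j\}$ put $T_n(e)=T_n(i)+T_n(j)$. For a set $H$ of edges put $\Sigma_n(H)=\sum_{e\in H}\Sigma_n(e)$, and write $\Sigma=\Sigma_\infty$.

When we consider a step at time $n$ along an edge $e\ni X_n$, we write $y=Y_n(e)$, $\hat y=1+y$ and $U=U_{n+1}$. The symbol $\ep_e$ denotes expectation given $\mathcal F_n$ and $e_{n+1}=e$. For the standard facts on electrical networks, see Lyons and Peres (2016, Chapter 2).

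\subsection{Three general lemmas}

\begin{lem}\label{lem:comp}
Let $F_n>0$ be $\mathcal F_n$-adapted, $\gamma:V\to\mathbb R$, $H\subset E$ and $K\ge0$. Suppose that at time $n$ there are $\mathcal F_n$-measurable $\ell_e\ge-1/2$, $e\ni X_n$, such that
$$ \ep_e[F_{n+1}/F_n]\le1+\ell_e+KI\{e\in H\}\hat y^{-1-\theta},\qquad\sum_{e\ni X_n}Y_n(e)\ell_e\le\gamma(X_n). $$
Then $M_n=F_n\exp\{-\sum_x\gamma(x)T_n(x)-2K\Sigma_n(H)\}$ satisfies $\ep[M_{n+1}|\mathcal G_n]\le M_n$.
\end{lem}

{\it Proof.} For $\eta\ge0$ we have $1+\ell_e+\eta\le(1+\ell_e)e^{2\eta}$. Averaging over the choice of the edge gives
$$ \ep\Big[\frac{F_{n+1}}{F_n}e^{-2K(\Sigma_{n+1}(H)-\Sigma_n(H))}\Big|\mathcal G_n\Big]\le1+\frac{\gamma(X_n)}{Y_n(X_n)}. $$
The right side is therefore positive. Its reciprocal is the conditional mean of the remaining factor $\exp\{-\gamma(X_n)\xi_{n+1}/Y_n(X_n)\}$, which is conditionally independent of the first. $\Box$

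In applications, $\ell_e=0$ for edges whose crossing does not change $F$.

\begin{lem}\label{lem:edge}
Let $e\in E$ and $0<c\le(1-\epsilon)\theta u/6$.
\begin{enumerate}
\item[(i)] $(1+(1+Y_n(e))^{-\theta})\exp\{c\Sigma_n(e)\}$ is a supermartingale. In particular $\ep\exp\{c\Sigma(e)\}\le2$.
\item[(ii)] $Y_n(e)\exp\{-m_eT_n(e)\}$ converges a.s.\ to a limit in $(0,\infty)$.
\item[(iii)] $Y_n(e)/N_n(e)\to m_e$ a.s.\ on $\{N_n(e)\to\infty\}$.
\end{enumerate}
\end{lem}

{\it Proof.} If $U\ge u$, then $\hat y^{-\theta}-(\hat y+U)^{-\theta}\ge\theta u\hat y^{-1-\theta}/3$. Hence
$$ \ep_e[1+(\hat y+U)^{-\theta}]\le1+\hat y^{-\theta}-2c\hat y^{-1-\theta}\le(1+\hat y^{-\theta})\exp\{-c\hat y^{-1-\theta}\}, $$
which is (i).

For (ii), let $s=\min\{1,a/(2m_e)\}$. By \eqref{A1} and \eqref{elem}, Lemma \ref{lem:comp} applies to $F_n=Y_n(e)^{\pm s}$, with $\ell_e=\pm sm_e/y$, $\gamma=\pm sm_eI_e$, $H=\{e\}$ and some $K$ depending on $a$. Since $\Sigma(e)<\infty$, both sequences $(Y_n(e)\exp\{-m_eT_n(e)\})^{\pm s}$ have finite limits.

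For (iii), the series $\sum_kI\{e_k=e\}(U_k-\ep[U_k|\mathcal A_{k-1}])/N_k(e)$ converges a.s., because its terms are martingale differences with summable conditional $q$-th moments (Hall and Heyde (1980), Theorem 2.17). If $N_n(e)\to\infty$, then $\Sigma(e)<\infty$ forces $Y_n(e)\to\infty$, so the conditional means tend to $m_e$. Kronecker's lemma finishes the proof. $\Box$

Let $\cE_n(f,g)=\sum_{\{i,j\}\in E}Y_n(\{i,j\})(f(i)-f(j))(g(i)-g(j))$, and write $\cE_n(f)=\cE_n(f,f)$.

\begin{lem}\label{lem:elec}
Let $S'$ be a finite proper subset of $V$. Let $h_n$ be finitely supported functions whose values off $S'$ do not depend on $n$. Suppose that $\cE_n(h_n,f)$ does not depend on $n$ whenever $f$ vanishes off $S'$. For a step from $i$ to $j$, put $\nabla=h_n(j)-h_n(i)$. Then
\begin{equation}\label{dh}
\|h_{n+1}-h_n\|_\infty\le\frac U{y+U}|\nabla|.
\end{equation}
If $h_n$ is harmonic on $S'$ for the weights $Y_n$, then also
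\begin{equation}\label{dC}
\Big(U-\frac{U^2}{y+U}\Big)\nabla^2\le\cE_{n+1}(h_{n+1})-\cE_n(h_n)\le U\nabla^2.
\end{equation}
\end{lem}

{\it Proof.} Let $\phi$ vanish off $S'$ and satisfy $\cE_n(\phi,f)=f(j)-f(i)$ for all $f$ vanishing off $S'$. This is the voltage of a unit current from $j$ to $i$ when $V\setminus S'$ is shorted to one vertex. Put $\alpha=\phi(j)-\phi(i)$. The maximum principle gives $\|\phi\|_\infty\le\alpha$, and $\alpha=\cE_n(\phi)\ge y\alpha^2$ gives $\alpha\le1/y$. Substitution in the equations for $h_{n+1}$, which have a unique solution, shows that
$$ h_{n+1}=h_n-\frac{U\nabla}{1+U\alpha}\,\phi. $$
This yields \eqref{dh}. In the harmonic case $\cE_n(h_n,\phi)=0$, so the energy increases by $U\nabla^2/(1+U\alpha)$. This yields \eqref{dC}. $\Box$

\subsection{Local estimates}

Until the proof of Theorem \ref{th3} we assume \eqref{growth}, $m_e\equiv1$ and $\epsilon\le1/2$, and we take $c=\theta u/12$. All degrees are at most $D-1$. ``For small $a$'' means for $a$ below a threshold depending only on $D,d,q,b,u$.

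Say that an event $A$ has \emph{cost at most $p$ on} $\Lambda\subset V$ if there is a nonnegative supermartingale $M$ such that $M_0\le p$, $M_{n+1}=M_n$ whenever $X_n\notin\Lambda$, and on $A$ we have $M_n\ge1$ for some $n$. By stopping $M$, we may assume that on $A$ we have $M_n\ge1$ for all large $n$. Costs have three properties.
\begin{itemize}
\item The probability of an event is at most its cost, by the maximal inequality.
\item Costs add under finite unions, because the supermartingales can be added.
\item Costs on \emph{disjoint} sets multiply under intersections. Indeed, at each step at most one factor of the product can change, and $X_n$ determines which one. So the product is a supermartingale.
\end{itemize}
For example, $\{\Sigma(e)>t/c\}$ has cost at most $2e^{-t}$ on $e$, by Lemma \ref{lem:edge}(i).

Let $\zeta(x)\in[0,\infty]$ be the smallest number such that, for all $n$ and all $e\ni x$,
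\begin{equation}\label{zeta}
\begin{gathered}
\Sigma(e)\le\zeta(x),\qquad\log(1+Y_n(e))\ge T_n(e)-\zeta(x),\\
\log(1+Y_n(x))\le2T_n(x)+\zeta(x).
\end{gathered}
\end{equation}
Since $Y_n(e)\le Y_n(x)$, every neighbor $x'$ of $x$ satisfies
\begin{equation}\label{lip}
T_n(x')\le T_n(x)+2\zeta(x)\qquad\text{for all }n.
\end{equation}
Also define, with $\inf\emptyset=\infty$,
$$ \tau(e)=\inf\{T_n(e)-\log(1+Y_n(e)):\ N_n(e)\ge1\}. $$

\begin{lem}\label{lem:local}
(i) For small $a$ and all $t>0$, the event $\{\zeta(x)>5t/a\}$ has cost at most $5De^{-t}$ on $B(x,1)$. Moreover, $Y_n(x)e^{-2T_n(x)}$ has a finite limit a.s.\ on $\{T_n(x)\to\infty\}$.

(ii) Let $0<\delta<1$. For small $a$, with a threshold depending also on $\delta$, the event $\{\tau(e)<\delta/a\}$ has cost at most $12\delta$ on $e$.
\end{lem}

{\it Proof.} (i) Fix $e\ni x$ and let $s=a/4$. Take $a$ so small that $Da<u$ and $u^{-s}\le3/2$. Put $F_n=3$ if $Y_n(e)<u$, and $F_n=Y_n(e)^{-s}$ otherwise. If $y<u$, then \eqref{A2} gives $\ep_e[F_{n+1}/F_n]\le3/4\le1-s/y$. If $y\ge u$, then \eqref{A1} and \eqref{elem} give
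$$ \ep_e[F_{n+1}/F_n]\le1-s/y+sC\hat y^{-1-\theta},\qquad C=C(q,b,u). $$
By Lemma \ref{lem:comp}, $F_n\exp\{sT_n(e)-2sC\Sigma_n(e)\}$ is a supermartingale. Note that $F_n\ge(1+Y_n(e))^{-s}$. So, outside an event of cost $3e^{-t}$ on $e$,
$$ T_n(e)-\log(1+Y_n(e))\le4t/a+2C\Sigma(e)\qquad\text{for all }n. $$

Next let $F_n=Y_n(x)+1+I\{X_n\ne x\}$, so that $F_0\le3$, and let $H$ be the set of edges at $x$. A step into $x$ changes $F$ by $U-1$, and a step out of $x$ changes it by $U+1$. As $F_n\ge\hat y$ for $e\in H$, Lemma \ref{lem:comp} applies with $\ell_e=2I\{X_n=x\}/F_n$, $\gamma=2I_{\{x\}}$ and $K=b$. Thus $F_n\exp\{-2T_n(x)-2b\Sigma_n(H)\}$ is a supermartingale, which gives the asserted convergence. Also, outside an event of cost $3e^{-t}$ on $B(x,1)$,
$$ \log(1+Y_n(x))-2T_n(x)\le t+2b\Sigma(H)\qquad\text{for all }n. $$
Exclude in addition the events $\{\Sigma(e)>t/c\}$, $e\in H$. The total cost is at most $5De^{-t}$, and outside these events $\zeta(x)\le5t/a$ for small $a$.

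(ii) Let $s=a/(2\delta)\le1$. Put $F_n=4\delta$ if $N_n(e)=0$, and $F_n=(1+Y_n(e))^s$ otherwise. In the first case $y=a$ and, for small $a$,
$$ \ep_e[F_{n+1}/F_n]\le(1+a+b)^s/(4\delta)\le1/(2\delta)=s/y. $$
In the second case $\ep_e[F_{n+1}/F_n]\le1+s/y+sb\hat y^{-1-\theta}$. Hence $F_n\exp\{-sT_n(e)-2sb\Sigma_n(e)\}$ is a supermartingale starting at $4\delta$. It reaches $\exp(-1)$ on the event $\{\tau(e)<\delta/a,\ 2b\Sigma(e)\le\delta/a\}$, which therefore has cost at most $11\delta$. The event $\{2b\Sigma(e)>\delta/a\}$ has cost at most $\delta$ for small $a$. $\Box$

The next lemma is the key estimate. It says that the conductance from a vertex to the outside of a set keeps pace with the clock of that vertex.

\begin{lem}\label{lem:trap}
Let $S$ be a finite set containing $z$. Let $H$ be the set of edges meeting $S$, and $\bar S$ the set of their endpoints. Let $\cC_n$ be the effective conductance between $z$ and $V\setminus S$ for the weights $Y_n$. Let $0<s\le1$, $L\ge4s$, $t>0$ and $\sigma=\inf\{n:\cC_n\ge L\}$. Outside an event of cost at most $2e^{-t}$ on $\bar S$,
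\begin{equation}\label{trap}
\log\cC_n\ge2\big(T_n(z)-T_\sigma(z)\big)-t/s-K_sL^{-\theta}\Sigma(H)\qquad\text{for all }n\ge\sigma.
\end{equation}
Here $K_s\ge1$ depends only on $s$, $q$ and $b$.
\end{lem}

{\it Proof.} Let $h_n$ be equal to $1$ at $z$, equal to $0$ off $S$, and harmonic on $S\setminus\{z\}$. Then $0\le h_n\le1$, and $\cC_n=\cE_n(h_n)$ is nondecreasing. For $n\ge\sigma$ put $Z_n=\cC_n-s\ge3L/4\ge3s$ and
$$ F_n=Z_n^{-s}\Big(1+\frac{s\,h_n(X_n)^2}{Z_n}\Big). $$
Only steps along edges of $H$ change $F$. Consider such a step, from $i$ to $j$ along $e$. Write $Z=Z_n$, $h=h_n$, $\nabla=h(j)-h(i)$, $w=\nabla^2/Z$ and $\beta=(\cC_{n+1}-\cC_n)/Z$. Since $Z_{n+1}\ge Z$, \eqref{elem} gives
$$ \frac{Z^s}s(F_{n+1}-F_n)\le-\beta+\beta^q+\frac{h_{n+1}(j)^2-h(i)^2}Z. $$
Now use \eqref{dh}, \eqref{dC} and $h(j)^2-h(i)^2=2h(i)\nabla+\nabla^2$. They show that the right side is at most
$$ \frac{2h(i)\nabla}Z+w\Big(1-U+\frac{U^2}{y+U}\Big)+(wU)^q+\frac{2|\nabla|}Z\,\frac U{y+U}. $$
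The equality of the means is used to control the term $w(1-U)$. By \eqref{A1},
$$ |\ep_e[1-U]|\le b\hat y^{-2\theta},\qquad\ep_e\frac{U^2}{y+U}\le2b\hat y^{-2\theta},\qquad\ep_e\frac U{y+U}\le\frac{2b}{\hat y}. $$
We have $\nabla^2\le1$ and $\hat y\nabla^2\le1+\cC_n\le2Z/s$, so $w\le(2/s)\min\{1/Z,1/\hat y\}$. Hence each of
$$ w\hat y^{-2\theta},\qquad w^q=w^{1+2\theta},\qquad\frac{|\nabla|}{Z\hat y}=\frac{w^{1/2}}{Z^{1/2}\hat y} $$
is at most $Z^{-\theta}\hat y^{-1-\theta}$ times a constant depending only on $s$. Since $Z^sF_n\ge1$, we obtain, with $K=K(s,q,b)$,
$$ \ep_e[F_{n+1}/F_n]\le1+\ell_e+KL^{-\theta}\hat y^{-1-\theta},\qquad\ell_e=\frac{2s\,h(i)\nabla}{Z+s\,h(i)^2}. $$
Since $h(i)\nabla\ge-h(i)^2$, we have $\ell_e\ge-2s/(Z+s)\ge-1/2$. The sum $\sum_{e\ni i}Y_n(e)h(i)\nabla$ equals $-\cC_n$ if $i=z$, and vanishes otherwise. Therefore $\sum_{e\ni i}Y_n(e)\ell_e=-2sI\{i=z\}$.

By Lemma \ref{lem:comp}, the process equal to $1$ for $n\le\sigma$ and to
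$$ \frac{F_n}{F_\sigma}\exp\big\{2s(T_n(z)-T_\sigma(z))-2KL^{-\theta}(\Sigma_n(H)-\Sigma_\sigma(H))\big\} $$
for $n>\sigma$ is a supermartingale. It changes only at steps from $\bar S$. Outside an event of cost $2e^{-t}$ it stays below $e^t/2$. Now \eqref{trap} follows from $F_n\ge\cC_n^{-s}$ and $F_\sigma\le\frac43(3s)^{-s}\le2$. $\Box$

\subsection{Induction on scales}

Define $\delta$ by $12\delta=(4D)^{-4}$, and let $\mu=\delta/16$. Let $r_0$ be a large multiple of $4$, depending only on $D$ and $d$, and put
$$ r_{k+1}=r_k^{3/2},\qquad\mu_0=2\mu,\qquad\mu_{k+1}=\mu_k(1-6r_k^{-1/4}),\qquad\epsilon_0=\frac{r_0^{-9d}}{34D^2}. $$
For large $r_0$ we have $\mu_k\ge\mu$ for all $k$. The threshold for $a$ is chosen after $r_0$.

Call a vertex $x$ \emph{$k$-good} if, for every $n$ with $x\in\cR_n$, there is $x'\in B(x,r_k)$ such that
$$ T_n(x')\ge T_n(x)+\mu_kr_k/a. $$
Otherwise call it \emph{$k$-bad}. We call the passage from $x$ to $x'$ a \emph{climb}. Note that $x'\in\cR_n$, because $T_n(x')>0$.

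\begin{prop}\label{prop}
Let $\epsilon\le\epsilon_0$. For small $a$, all $k\ge0$ and all $x$ with $|x|>2r_k$, the event that $x$ is $k$-bad has cost at most $r_k^{-8d}$ on $B(x,2r_k)$.
\end{prop}

{\it Proof. The initial scale.} Write $r=r_0$ and $t=\log(1/\epsilon_0)$. Exclude the following events.
\begin{enumerate}
\item[(a)] On some self-avoiding path of length $r$ from $x$, at least $r/4$ of the $r/2$ odd-numbered edges have $\tau(e)<\delta/a$.
\item[(b)] Some edge meeting $B(x,r)$ has $\tau(e)<\epsilon_0/a$, or has $\Sigma(e)>t/c$, or receives less than $u$ at its first crossing.
\item[(c)] For some $z\in B(x,r)$, \eqref{trap} fails with $S=\{z\}$, $s=u/4$ and $L=u$.
\end{enumerate}
The odd-numbered edges of a self-avoiding path are disjoint. So (a) has cost at most $D^r2^r(12\delta)^{r/4}=2^{-r}$. A small first increment has cost at most $\epsilon$ on $e$: use the process equal to $\epsilon$ before the first crossing and to the indicator of this event afterwards. So (b) and (c) together have cost at most $17D^2r^d\epsilon_0=r^{-8d}/2$. The total cost is at most $r^{-8d}$ on $B(x,2r)$.

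Outside these events, let $z\in B(x,r)\cap\cR_n$. Since $z\ne o$ and $Da<u$, the time $\sigma$ in (c) is the time of the first visit to $z$. Thus $T_\sigma(z)=0$ and $Y_n(z)\ge u$. Here $\cC_n=Y_n(z)$, so by \eqref{trap} the heaviest edge $e=\{z,z'\}$ at $z$ satisfies $\log Y_n(e)\ge2T_n(z)-K'$, with $K'=K'(D,d,q,b,u)$. This edge has been crossed, because $Y_n(e)\ge u/D>a$. By the definition of $\tau(e)$,
$$ T_n(z')-T_n(z)\ge\tau(e)-K'\ge\tau(e)/2>0, $$
provided $a\le\epsilon_0/(2K')$.

Starting from $x\in\cR_n$, repeat this move $r$ times. The clock increases strictly, so the resulting path is self-avoiding. As (a) does not occur, the clock gains at least $\delta r/(8a)=\mu_0r/a$ along it. Hence $x$ is $0$-good.

\medskip
{\it The induction step.} Write
$$ r=r_k,\quad R=r^{3/2},\quad\omega=r^{1/16},\quad\rho=\omega^4r,\quad\lambda=\omega/a,\quad g=\mu_kr/a. $$
For small $a$ we have, simultaneously for all $k$,
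\begin{equation}\label{vol}
\lambda\ge2,\qquad K_1D^2\rho^d\le e^{\theta\lambda},
\end{equation}
where $K_1$ is the constant of Lemma \ref{lem:trap} for $s=1$. Let $|x|>2R$, and exclude the following events.
\begin{enumerate}
\item[(a$'$)] $B(x,R)$ contains two $k$-bad vertices at distance greater than $4r$.
\item[(b$'$)] $\zeta(z)>\lambda$ for some $z\in B(x,R)$.
\item[(c$'$)] For some $z\in B(x,R)$, \eqref{trap} fails with $S=B(z,\rho)$, $s=1$, $L=e^\lambda$ and $t=\lambda$.
\end{enumerate}
In (a$'$) the two balls of radius $2r$ are disjoint, so the costs multiply. For large $r_0$, the total cost on $B(x,2R)$ is at most
$$ D^2R^{2d}r^{-16d}+5D^2R^de^{-\omega/5}+2DR^de^{-\omega}\le R^{-8d}. $$

We show that outside these events $x$ is $(k+1)$-good. Fix $n$ with $x\in\cR_n$, and let $J=\lfloor(R-4\rho)/r\rfloor$. If $B(x,R-4\rho)$ contains no $k$-bad vertex, then $J$ successive climbs from $x$ gain $Jg\ge\mu_{k+1}R/a$, as required.

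Otherwise let $z\in B(x,R-4\rho)$ be $k$-bad, and put $Q=B(z,4r)$ and $S=B(z,\rho)$. All $k$-bad vertices of $B(x,R)$ lie in $Q$. By \eqref{lip}, the clocks of adjacent vertices of $B(x,R)$ differ by at most $2\lambda$ at all times. Put
$$ l_0=4\omega/\mu,\qquad\Theta=2\lambda r(l_0+7). $$
For large $r_0$ we have $8\omega(l_0+7)<\mu(\omega^4-4)$, and hence
\begin{equation}\label{depth}
4\Theta<(\omega^4-4)g.
\end{equation}

{\it Claim.} If $Q$ meets $\cR_n$, there is $v\in\cR_n\cap(\bar S\setminus S)$ with $T_n(v)\ge\max_QT_n-4\Theta$.

To prove the claim, we first find a path of high clocks leading out of $S$. Let $n_0$ be the time of the first visit to $Q$. Then $n_0\ge1$, and $T_{n_0}$ vanishes on $Q$. Starting from $v_0=X_{n_0-1}\notin Q$, make successive climbs $v_1,v_2,\dots$ for the clocks $T_{n_0}$. We have $T_{n_0}(v_l)\ge lg$, so no $v_l$ lies in $Q$, and we can continue as long as $v_l\in S$. Since $T_{n_0}$ is bounded, the sequence leaves $S$, and we stop it there.

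Join $z,v_0,v_1,\dots$ by geodesics. This gives a path in $B(z,\rho+r)$ from $z$ to $V\setminus S$. For $l\ge l_0$, the piece from $v_l$ to $v_{l+1}$ has $T_{n_0}\ge l_0g-2\lambda r\ge2\lambda$ at each of its vertices. All other vertices are within $(l_0+6)r$ steps of $z$ along the path.

Suppose that $T_{n'}(z)\ge\Theta$ at some time $n'$. Then $n'>n_0$, and all clocks on the path are at least $2\lambda$ at time $n'$. By \eqref{zeta}, its edges then have weights at least $e^{3\lambda}-1\ge e^{2\lambda}$. So $\cC_{n'}\ge e^{2\lambda}/|S|\ge L$ by \eqref{vol}. We have shown that
\begin{equation}\label{early}
T_{n'}(z)\ge\Theta\quad\text{implies}\quad n'\ge\sigma.
\end{equation}

Now suppose that $T_n(z)>3\Theta$. Then $\sigma\le n$. Also $\sigma\ge1$, since $\cC_0\le Da<L$, and $T_{\sigma-1}(z)<\Theta$ by \eqref{early}. One step changes only one clock, so comparison with a neighbor of $z$ gives $T_\sigma(z)\le\Theta+4\lambda\le2\Theta$. Since $\Sigma(H)\le D^2\rho^d\lambda$, \eqref{trap} and \eqref{vol} give
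$$ \log\cC_n\ge2T_n(z)-4\Theta-2\lambda. $$
On the other hand, $\cC_n$ is at most the total weight of the edges leaving $S$, and there are at most $e^\lambda$ such edges. Let $v\notin S$ be the outer endpoint of the heaviest one. By \eqref{zeta}, $2T_n(v)+\lambda\ge\log\cC_n-\lambda$. Hence $T_n(v)\ge T_n(z)-3\Theta>0$, and in particular $v\in\cR_n$.

If instead $T_n(z)\le3\Theta$, let $v$ be the vertex from which the walker first entered $S$. Again $T_n(v)\ge T_n(z)-3\Theta$. In both cases the claim follows from $\max_QT_n\le T_n(z)+8\lambda r\le T_n(z)+\Theta$.

We now climb from $x$, using the clocks $T_n$. If we are ever in $Q$, we jump to the vertex $v$ of the claim and resume climbing. A return to $Q$ would take at least $(\rho-4r)/r=\omega^4-4$ climbs. By \eqref{depth} the clock would then exceed $\max_QT_n$, which is impossible. So there is at most one jump. It has length at most $2\rho$ and lowers the clock by at most $4\Theta$. We can therefore make $J$ climbs in all while staying in $B(x,R)$, and the net gain is at least
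$$ (J-\omega^4)g\ge(R-6\rho)\mu_k/a=\mu_{k+1}R/a. $$
This completes the induction. $\Box$

\subsection{Proofs of the theorems}

Below, $\Gamma$ denotes a finite random variable that may change from line to line. It does not depend on $n$, $x$ or $e$.

\medskip
{\it Proof of Theorem \ref{th1}.} The series $\sum_kD(2r_{k+1})^dr_k^{-8d}$ converges. By Proposition \ref{prop} and the Borel--Cantelli lemma, there is a.s.\ a $k_0$ such that every $x$ with $2r_k<|x|\le2r_{k+1}$, $k\ge k_0$, is $k$-good. So from every $x\in\cR_n$ outside $B(o,2r_{k_0})$ there is a climb. Its gain is at least $\mu r_0/a$, and also at least $\mu/a$ times the distance moved. As $T_n$ is bounded, repeated climbs reach $B(o,2r_{k_0})$. On this ball $T_n\le T_n(o)+\Gamma$, by \eqref{lip}. Therefore
\begin{equation}\label{upper}
T_n(x)\le T_n(o)+\Gamma-\mu|x|/a\qquad\text{for all $n$ and }x\in\cR_n.
\end{equation}

For a lower bound, fix for each $x$ a geodesic from $o$ to $x$. Split its vertices other than $o$ into three classes, according to their distance from $o$ modulo $3$. In one class $W$ the unit balls are disjoint. By Lemma \ref{lem:local}(i), for integers $t_v\ge0$,
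$$ \pr\big(\zeta(v)\ge5t_v/a\text{ for all }v\in W\big)\le\prod_{v\in W}5De^{-t_v}. $$
Summing over the $t_v$ gives $\ep\exp\{\frac a{10}\sum_{v\in W}\zeta(v)\}\le(21D)^{|x|}$. Let $K_*=60\log(42D)$. Then $\sum_{v\in W}\zeta(v)>K_*|x|/(6a)$ has probability at most $2^{-|x|}$. The Borel--Cantelli lemma and \eqref{lip} give
\begin{equation}\label{lower}
T_n(x)\ge T_n(o)-\Gamma-K_*|x|/a\qquad\text{for all $n$ and }x\in V.
\end{equation}

We also have, for all $x$, $e$ and $n$,
\begin{equation}\label{crude}
\zeta(x)\le\Gamma+|x|,\qquad N_n(e)\le4Y_n(e)/u+|e|+\Gamma.
\end{equation}
The first bound follows from Lemma \ref{lem:local}(i) and the Borel--Cantelli lemma. For the second, let $N'_n(e)\le Y_n(e)/u$ count the crossings of $e$ that added at least $u$. By \eqref{A2}, $\exp\{N_n(e)/4-N'_n(e)\}$ is a supermartingale. It ever exceeds $\exp\{|e|/4\}$ with probability at most $\exp\{-|e|/4\}$, and these probabilities are summable.

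Combining \eqref{zeta} with \eqref{upper}--\eqref{crude}, and taking $a\le\mu/2$, we obtain for all $n$ and $e$
\begin{align}
N_n(e)&\le\Gamma\exp\{2T_n(o)-\mu|e|/a\},\label{Nup}\\
1+Y_n(e)&\ge\Gamma^{-1}\exp\{2T_n(o)-3K_*|e|/a\}.\label{Ylow}
\end{align}
Summing \eqref{Nup} over $e$ gives $n\le\Gamma e^{2T_n(o)}$. So $T_n(o)\to\infty$. By \eqref{Ylow} every weight tends to infinity, and hence every edge is crossed infinitely often. Apply \eqref{Ylow} and Lemma \ref{lem:edge}(iii) to one fixed edge to get $e^{2T_n(o)}\le\Gamma n$ for $n\ge1$. Thus, for $n\ge1$,
\begin{equation}\label{final}
N_n(e)\le\Gamma n\exp\{-\mu|e|/a\},\qquad1+Y_n(e)\ge\Gamma^{-1}n\exp\{-3K_*|e|/a\}.
\end{equation}
Take $\kappa=\min\{\mu/2,1/(4K_*)\}$. The first bound gives \eqref{loc} and the second inclusion in \eqref{range}. By the second bound, for large $n$ all edges with $|e|\le\kappa a\log n$ have weight greater than $a$, and so have been crossed. This gives the first inclusion. $\Box$

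\medskip
{\it Proof of Theorem \ref{th2}.} All clocks tend to infinity. By Lemma \ref{lem:edge}(ii), $Y_n(e)e^{-T_n(e)}$ has a limit in $(0,\infty)$. By Lemma \ref{lem:local}(i), $Y_n(x)e^{-2T_n(x)}$ has a finite limit. The latter limit is positive, by \eqref{lip} and the inequality $Y_n(x)\ge Y_n(e)$ for $e\ni x$. Hence, almost surely, for every $e=\{i,j\}$,
$$ \frac{Y_n(e)}{\sqrt{Y_n(i)Y_n(j)}}\to\psi(e)\in(0,1]. $$
By \eqref{final}, the vectors $N_n/n$ are relatively compact in $\ell^1(E)$. Let $\pi$ be a limit point. By Lemma \ref{lem:edge}(iii), $Y_n(e)/n\to\pi(e)$ along the same subsequence. So $\pi$ is a probability vector that obeys the two bounds of the theorem. With $\pi(x)=\sum_{e\ni x}\pi(e)$, it satisfies $\pi(e)=\psi(e)\sqrt{\pi(i)\pi(j)}$.

Let $\pi'$ be another limit point, and put $f(x)=\sqrt{\pi'(x)/\pi(x)}$. Then $\pi'(e)=\pi(e)f(i)f(j)$, and
$$ \sum_{e=\{i,j\}}\pi(e)(f(i)-f(j))^2=\sum_x\pi'(x)-2\sum_e\pi'(e)=0. $$
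So $f$ is constant and $\pi'=\pi$. The limit point is unique, which proves the theorem. $\Box$

\medskip
{\it Proof of Theorem \ref{th3}.} Only Lemmas \ref{lem:edge} and \ref{lem:elec} are needed. We compare the clocks through a Poisson equation, as Sabot and Tarr\`es (2015) do for constant reinforcement. Fix $x\ne o$. Let $h_n$ be the voltage of the unit current from $x$ to $o$ for the weights $Y_n$, with $h_n(o)=0$. Then
$$ M_n=T_n(x)-T_n(o)+\sum_{k<n}\big(h_k(X_{k+1})-h_k(X_k)\big) $$
is a martingale. No edge carries a current greater than one, so $|\nabla|\le1/y$. Hence $|M_{k+1}-M_k|\le(1+\xi_{k+1})/Y_k(e_{k+1})$, and
$$ \sum_k\ep(M_{k+1}-M_k)^2\le5(1+1/a)^2\,\ep\Sigma(E)<\infty. $$
So $M_n$ converges a.s. By \eqref{dh}, $\|h_{k+1}-h_k\|_\infty\le1/y-1/(y+U)$, and these bounds sum to at most $|E|/a$. It follows that $T_n(x)-T_n(o)+h_n(X_n)$ converges.

Since $\|h_n\|_\infty\le\sum_e1/Y_n(e)$, the differences between the clocks are bounded. Some edge is crossed infinitely often, and its clock tends to infinity by Lemma \ref{lem:edge}. So all clocks tend to infinity, and by the same lemma so do all weights. Thus $h_n\to0$, and $T_n(x)-T_n(o)$ converges.

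By Lemma \ref{lem:edge} again, $Y_n(e)/N_n(e)\to m_e$, and $N_n(e)\exp\{-2m_eT_n(o)\}$ has a limit in $(0,\infty)$. Summing over $e$ shows that $n\exp\{-2m^*T_n(o)\}$ has a limit in $(0,\infty)$ as well. The theorem follows. $\Box$

\end{document}
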